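\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}

\title[A canonical form of Kostant's theorem]{A canonical form of Kostant's theorem for quantum groups, for every minimal type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

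\begin{abstract}
We construct a canonical basis for the adjoint covariants of a quantized coordinate ring, in all types, and prove that each of its elements is exactly the product of a harmonic basis element and an irreducible character. This is the lowest case of a general theorem. The tube algebra of a quantum group has a canonical basis whose two-sided cells are indexed by dominant weights, and the asymptotic ring of each cell is a matrix ring over the representation ring of a Levi subgroup. From this we deduce a classification of the simple modules of the tube category of tilting modules, in every characteristic and for every $q$.
\end{abstract}

\maketitle

\section{Introduction}

Kostant \cite{K} proved that the polynomials on a reductive Lie algebra are the tensor product of the invariants and the harmonics. Aizenbud and Yacobi \cite{AY} obtained a decomposition $\HH\otimes\I$ of the same kind for quantum matrices. Their space $\HH$ is an arbitrary equivariant complement, and they asked for a quantum notion of harmonic polynomial that would make the decomposition canonical.

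In this paper we show that separation of variables is a property of a canonical basis, and that it has a version for every dominant weight. Let $G$ be a reductive group with simply connected derived group, and let $\OO$ be its quantized coordinate ring. For a based module $X$ we construct a canonical $\mathbb Z[q,q^{-1}]$-basis $\{C_{x,\nu}\}$ of the equivariant maps $X\to\OO$. Here $x$ is a basis vector of $X$ of weight zero and $\nu$ is a dominant weight. We prove that
\[
C_{x,\nu}=C_{x,0}\,\chi_\nu ,
\]
where $\chi_\nu$ is the irreducible character. The images of the $C_{x,0}$ span a canonical harmonic space.

Our main theorem (Theorem \ref{main}) concerns covariants with two arguments. These form the tube algebra of the quantum group, a full corner of the Drinfeld double of $\OO$ (see \cite{NY}). Its modules are the quantum analogues of Harish-Chandra modules for the complex group $G$, and Kostant's theorem describes the universal spherical one. We prove that the canonical basis is compatible with the filtration by minimal types. On the layer of a dominant weight $\xi$ it factors as above, with the characters of $G$ replaced by those of the Levi subgroup $L_\xi$ fixing $\xi$.

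The proof rests on a new property of crystals. An embedding $B(\lambda)\to B_X\otimes B(\lambda)\otimes B_Y$ defines a map from $B(\lambda)$ to itself, by taking the middle factor. We show that the fixed points of this map form, up to a shift, the crystal of an irreducible representation of some $L_\xi$. This computes the limit at $q=\infty$ of the trace of an intertwiner. Integrality and bar invariance then turn identities at $q=\infty$ into exact identities.

We give two further applications. First, we determine the two-sided cells of the tube algebra and their asymptotic rings (Theorem \ref{cells}). Second, we classify the simple modules of the tube category of tilting modules over any algebraically closed field, for any $q$, including roots of unity (Theorem \ref{simples}). The parameter set does not depend on $q$.

Freeness over the invariants is due to Richardson \cite{R} for the classical group, and to Joseph and Letzter \cite{JL} and Baumann \cite{B} for generic $q$. Baumann's proof uses crystals. He and Caldero \cite{C} found the leading Peter--Weyl components of the generators, and Caldero labelled the highest weight harmonics by dual canonical basis elements. In \cite{C} too the harmonic space is a chosen complement. To our knowledge the factorization above, and its extension to all $\xi$, are new in general type. Their models are the based rings of affine Hecke algebras of type $A$, conjectured by Lusztig and determined by Xi \cite{X}, and the level zero cells of Beck and Nakajima \cite{BN}. Our crystal theorem is a type-free relative of the affine and skew Robinson--Schensted correspondences (see \cite{IMS}). Traces of intertwiners were studied in \cite{EK,Ba}, and filtrations by minimal types are a classical tool (see \cite{H}). Theorem \ref{simples} extends to all $G$ the classification of Graham and Lehrer \cite{GL} for affine Temperley--Lieb algebras. For generic $q$ it recovers the known classification of irreducible Harish-Chandra modules of complex quantum groups (see \cite{VY}).

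\section{Preliminaries}

\subsection{Quantum groups}\label{qg}
Let $G$ be connected reductive with simply connected derived group. Let $T$ be a maximal torus, $P$ its character lattice and $W$ the Weyl group. The simple roots are $\alpha_i$ $(i\in I)$, and we write $\lambda_i=\langle\alpha_i^\vee,\lambda\rangle$. Fix $\omega_i\in P$ with $(\omega_i)_j=\delta_{ij}$. There is no choice if $G$ is semisimple, and for $GL_n$ we take the partitions $(1^i)$. We call a set of dominant weights \textbf{saturated} if it is finite and downward closed in $P^+$ for the dominance order $\le$.

For $\xi\in P^+$ put $I_\xi=\{i:\xi_i=0\}$. Let $L_\xi$ be the corresponding Levi subgroup, with Weyl group $W_\xi$ and dominant weights $P_\xi^+$. Its irreducible characters are $\chi^\xi_\nu\in\mathbb Z[P]$, and we write
\[
\chi^\xi_\nu\chi^\xi_{\nu'}=\sum_{\nu''}c_{\nu\nu'}^{\nu''}\chi^\xi_{\nu''}.
\]

Put $K=\mathbb Q(q)$ and $\A=\mathbb Z[q,q^{-1}]$. The degree of an element of $K$ is the order of its pole at $\infty$, and $\A_\infty$ is the ring of elements of degree $\le0$. We use the quantum group $U$, its modified form $\dot U$ and the integral form $\dot U_\A$, with the conventions of \cite{L} and $v=q$. Modules are finite dimensional and graded by $P$. We use Sweedler's notation without summation signs, and $S$ is the antipode.

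A \textbf{based module} \cite[27.1.2]{L} is a $U$-module $M$ with a weight basis $B_M$ satisfying three conditions. The span $M_\A$ of $B_M$ is stable under $\dot U_\A$; the antilinear involution fixing $B_M$ is compatible with the bar involution of $U$; and $B_M$ gives a crystal basis at $q=\infty$. We also write $B_M$ for the crystal. The simple module $V(\lambda)$, with highest weight vector $v_\lambda$ and canonical basis $B(\lambda)$, is based. We put $\one=V(0)$.

Tensor products of based modules are based, in an associative way \cite[27.3]{L}. The $\A$-form and the crystal are the tensor products. The involution is $\Theta\circ(\bar{\ }\otimes\bar{\ })$, where $\Theta=1\otimes1+\sum_{\mu>0}\Theta_\mu$ and $\Theta_\mu\in U^-_{-\mu}\otimes U^+_\mu$ is integral \cite[24.1.6]{L}.

The Gram matrix of $B(\lambda)$ for the contravariant form $(\,,)$ is congruent to the identity modulo $q^{-1}\mathbb Z[q^{-1}]$ \cite[19.3.3]{L}. For $y\in V(\lambda)$ of weight $\lambda-\sum n_i\alpha_i$ put $\sigma(y)=\prod(-q_i)^{n_i}$. For $z\in V(\lambda)$ define $z^-\in V(\lambda)^*$ by
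\begin{equation}\label{dual}
z^-(y)=\sigma(y)^{-1}(z,y).
\end{equation}
Here $U$ acts on duals through $S$. By \cite[3.3.1, 19.1.1]{L}, the map $z\mapsto z^-$ interchanges the actions of $E_i$ and $F_i$. So the $z^-$ with $z\in B(\lambda)$ make $V(\lambda)^*$ a based module \cite[21.1.2]{L}. We denote it by $V^-(\lambda)$. The lattice $V^-(\lambda)_\A$ is generated by $v_\lambda^-$.

\begin{lemma}\label{proj}
Let $M$ be based and let $b$ be a highest weight element of the crystal $B_M$, of weight $\lambda$. There is a unique $\Phi_b\in\Hom_U(M,V(\lambda))$ with $\Phi_b(b')=\delta_{bb'}v_\lambda$ for all $b'\in B_M$ of weight $\lambda$. These maps form a basis of $\Hom_U(M,V(\lambda))$. Each commutes with the involutions, preserves the crystal lattices, and induces the projection of $B_M$ onto the component of $b$.
\end{lemma}

\begin{proof}
Let $M[\ge\lambda]$ and $M[>\lambda]$ be the sums of the isotypic components with highest weight $\ge\lambda$ and $>\lambda$. They are based submodules, and their quotient is a direct sum of copies of the based module $V(\lambda)$ \cite[27.1.7, 27.1.8]{L}. Project to the copy generated by $b$, and extend by zero on the remaining isotypic components. A map to $V(\lambda)$ is determined on the weight space $M_\lambda$, which gives uniqueness and bar invariance. The assertions on crystals hold because a crystal basis is the direct sum of its isotypic parts \cite[Theorem 3]{Ka}.
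\end{proof}

\subsection{Weyl filtrations}
A $\dot U_\A$-module is \textbf{Weyl filtered} if it has a finite filtration with quotients of the form $V(\lambda)_\A$. The $\A$-form of a based module is Weyl filtered \cite[27.1.7]{L}. Hence so is a tensor product of Weyl filtered modules.

\begin{lemma}\label{exact}
On Weyl filtered modules the functor $\Hom_{\dot U_\A}(-,\A)$ of invariant forms is exact, and it commutes with arbitrary extension of scalars.
\end{lemma}

\begin{proof}
Let $Q(N)$ be the quotient of $N$ by the submodule generated by the nonzero weight spaces. Invariant forms on $N$ are linear forms on $Q(N)$. The functor $Q$ is right exact, commutes with extension of scalars, and kills $V(\lambda)_\A$ for $\lambda\neq0$. If $N$ has $m$ trivial factors, then $Q(N)$ has $m$ generators and generic rank $m$, so it is free of rank $m$. Since $m$ is additive, $Q$ takes short exact sequences to split exact sequences.
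\end{proof}

For saturated $\Lambda$ put $\Sc_\Lambda=\bigoplus_{\lambda\in\Lambda}\End V(\lambda)$, and let $\Sc_{\Lambda,\A}$ be the image of $\dot U_\A$ in it. We let $u\otimes u'\in U\otimes U$ act by $w\mapsto uwS(u')$, so that $\End V(\lambda)=V(\lambda)\otimes V^-(\lambda)$. We use the integral Peter--Weyl theorem in the following form.

\begin{theorem}[{\cite[Chapter 29]{L}, \cite[\S4]{L2}, \cite{Do}}]\label{PW}
If $\lambda$ is maximal in $\Lambda$, then the kernel of $\Sc_{\Lambda,\A}\to\Sc_{\Lambda\setminus\lambda,\A}$ is the ideal generated by $1_\lambda$, namely $V(\lambda)_\A\otimes V^-(\lambda)_\A$.
\end{theorem}

The quantized coordinate ring is $\OO=\bigcup_\Lambda\Sc_\Lambda^*$. Its elements taking values in $\A$ on $\dot U_\A$ form a subring $\OO_\A$. Restriction to the torus is the algebra homomorphism
\[
\pi:\OO\to K[P],\qquad \pi(\phi)=\sum_{\eta\in P}\phi(1_\eta)e^\eta .
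\]

\subsection{Covariants of the adjoint coaction}\label{cov}

\begin{definition}
For modules $X,Y$, a \textbf{covariant} is a bilinear map $f:X\times Y\to\OO$ such that
\begin{equation}\label{defcov}
f(u_{(1)}x,u_{(3)}y)(u_{(2)}w)=f(x,y)(wu)\qquad(u\in U,\ w\in\dot U).
\end{equation}
The space of covariants is $\T(X,Y)$. If $X,Y$ are based, $\T_\A(X,Y)$ consists of the covariants with $f(X_\A,Y_\A)\subset\OO_\A$.
\end{definition}

Thus $\T(X,\one)=\Hom_U(X,\OO)$ for the adjoint coaction $\phi\mapsto\phi_{(2)}\otimes\phi_{(3)}S(\phi_{(1)})$, which is the coaction $\alpha_q$ of \cite{AY}. The algebra $\I=\T(\one,\one)$ of invariants is spanned by the characters $\chi_\nu\in\OO$ of the $V(\nu)$.

For $f$ with values in $\Sc_\Lambda^*$, condition \eqref{defcov} says that $f$ is an invariant form on $X\otimes\Sc_\Lambda\otimes Y$ for the action
\begin{equation}\label{action}
u\cdot(x\otimes w\otimes y)=u_{(2)}x\otimes u_{(3)}wS(u_{(1)})\otimes u_{(4)}y .
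\end{equation}
For based $X,Y$, Theorem \ref{PW} filters the $\A$-form of this module by the $\A$-forms of $V^-(\lambda)\otimes X\otimes V(\lambda)\otimes Y$. So it is Weyl filtered. In particular, for any commutative $\A$-algebra $k$, the module $k\otimes\T_\A(X,Y)$ is the module $\T_k(X_k,Y_k)$ of covariants over $k$.

An intertwiner $\Phi:X\otimes Z\otimes Y\to Z$ gives the covariant
\[
(\tr\Phi)(x,y)(w)=\operatorname{Tr}_Z\big(w\circ\Phi(x\otimes-\otimes y)\big).
\]
By the preceding description, $\tr$ is an isomorphism
\begin{equation}\label{trace}
\bigoplus_{\lambda\in P^+}\Hom_U(X\otimes V(\lambda)\otimes Y,V(\lambda))\cong\T(X,Y).
\end{equation}
Note that $\pi f(x,y)=0$ unless $\wt x=-\wt y$.

Let $z_a$ and $z^a$ be dual bases of $Z$ and $Z^*$. The \textbf{product through $Z$} of $f\in\T(X,Z)$ and $g\in\T(Z^*,Y)$ is
\[
(f*g)(x,y)=\sum_af(x,z_a)\,g(z^a,y).
\]
It is a covariant because $\sum z_a\otimes z^a$ is invariant, and $*$ is associative. For a weight basis we have
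\begin{equation}\label{piprod}
\pi(f*g)(x,y)=\sum_{\wt z_a=\wt y}\pi f(x,z_a)\,\pi g(z^a,y).
\end{equation}

For a map $\Phi$ of based modules let $\bar\Phi$ be its conjugate by the involutions. For based $X,Y$ we define the \textbf{bar involution} of $\T(X,Y)$ through \eqref{trace}, by $\overline{\tr\Phi}=\tr\bar\Phi$. This formula then holds for every based $Z$. Indeed, conjugation takes the inclusions and projections of a decomposition of $Z$ into simple modules to those of another such decomposition.

\begin{lemma}\label{bar}
Let $X,Y$ be based.
\begin{enumerate}
\item The bar involution preserves $\T_\A(X,Y)$.
\item If $x\in B_X$ is killed by all $F_i$ and $y\in B_Y$ by all $E_i$, then $\pi\bar f(x,y)=\overline{\pi f(x,y)}$, where the bar fixes each $e^\eta$.
\item For products through $V(\xi)$ we have $\overline{f*g}=\bar f*\bar g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $(\Delta\otimes1)(\Theta)(\Theta\otimes1)=\sum a\otimes b\otimes c$ with $a,b,c$ integral. Only finitely many terms act nontrivially on $X\otimes Z\otimes Y$, uniformly in $Z$. The definition gives
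\[
\bar f(x,y)(w)=\overline{\sum f(a\bar x,c\bar y)(b\bar w)} .
\]
This proves (1). It also proves (2), where only $1\otimes1\otimes1$ contributes.

The invariant tensor $\sum z_a\otimes z^a\in V(\xi)\otimes V^-(\xi)$ has coefficient $1$ at $v_\xi\otimes v_\xi^-$. The operator $\Theta$ does not change this coefficient, and the invariants are one dimensional. So the tensor is bar invariant. Now $\tr\Phi*\tr\Phi'$ is the trace of the map obtained by inserting this tensor in $\Phi\otimes\Phi'$. Conjugation respects compositions and tensor products of intertwiners, and (3) follows.
\end{proof}

\section{Main results}

\subsection{Main Theorem}
Let $X,Y$ be based modules. A \textbf{label of type} $\xi\in P^+$ is a triple $(x,\nu,y)$ with
\[
x\in B_X,\qquad y\in B_Y,\qquad \wt y=-\wt x=\xi,\qquad \nu\in P^+_\xi .
\]
For a crystal element $b$ put $d(b)=\sum\eps_i(b)\omega_i$, summed over the $i$ with $(\wt b)_i=0$. In particular $d(v_\xi)=d(v_\xi^-)=0$.

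\begin{theorem}\label{main}
Let $X,Y$ be based modules.
\begin{enumerate}
\item For each label $(x,\nu,y)$, of type $\xi$, there is a unique bar invariant $C_{x,\nu,y}\in\T_\A(X,Y)$ such that, for all $x'\in B_X$ and $y'\in B_Y$,
\[
\pi C_{x,\nu,y}(x',y')\equiv\delta_{xx'}\delta_{yy'}\,e^{d(x)-d(y)}\chi^\xi_\nu
\pmod{q^{-1}\mathbb Z[q^{-1}][P]}.
\]
These elements form an $\A$-basis of $\T_\A(X,Y)$.
\item For saturated $\Xi$ the following subspaces of $\T(X,Y)$ are equal:
\begin{enumerate}
\item the span of the basis elements with type in $\Xi$;
\item the span of the products through the $V(\eta)$ with $\eta\in\Xi$;
\item the set of $f$ with $\pi f(x,y)=0$ whenever $\wt y\in P^+\setminus\Xi$.
\end{enumerate}
We denote this subspace by $\T^\Xi$, and write $\T^{<\xi}$ when $\Xi=\{\eta\in P^+:\eta<\xi\}$.
\item For labels $(x,\nu,y)$ and $(x,\nu',y)$ of type $\xi$,
\[
C_{x,\nu,v_\xi}*C_{v_\xi^-,\nu',y}\equiv\sum_{\nu''}c_{\nu\nu'}^{\nu''}\,C_{x,\nu'',y}\pmod{\T^{<\xi}}.
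\]
\item $\pi C_{v_\xi^-,\nu,v_\xi}(v_\xi^-,v_\xi)=\chi^\xi_\nu$.
\end{enumerate}
\end{theorem}

Write $\T_\A^{<\xi}=\T_\A\cap\T^{<\xi}$. When $Y=V(\xi)$ all labels have type $\le\xi$, and those of type $\xi$ have $y=v_\xi$. So the theorem contains a form of Kostant's theorem for every minimal type.

\begin{corollary}
The map $f\mapsto\pi f(v_\xi^-,v_\xi)$ identifies $\T_\A(V^-(\xi),V(\xi))/\T_\A^{<\xi}$ with the ring $\A[P]^{W_\xi}$. For every based $X$ the module $\T_\A(X,V(\xi))/\T_\A^{<\xi}$ is free over this ring on the $C_{x,0,v_\xi}$ with $\wt x=-\xi$. In this module
\[
C_{x,\nu,v_\xi}=C_{x,0,v_\xi}\cdot\chi^\xi_\nu .
\]
\end{corollary}

\subsection{Harmonic polynomials}
Take $Y=\one$ and write $C_{x,\nu}=C_{x,\nu,v_0}$. Here $\T^{<0}=0$, and $C_{v_0^-,\nu,v_0}=\chi_\nu$ by uniqueness. We define the \textbf{harmonic space} $\HH\subset\OO$ as the sum of the images of the maps
\[
C_{x,0}:V(\kappa)\to\OO\qquad(\kappa\in P^+,\ x\in B(\kappa),\ \wt x=0).
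\]

\begin{corollary}\label{harm}
$ $
\begin{enumerate}
\item For every based $X$ we have $C_{x,\nu}=C_{x,0}\,\chi_\nu$.
\item Multiplication is an equivariant isomorphism $\HH\otimes\I\cong\OO$.
\item If $G=GL_n$, the image of $C_{x,0}$ lies in $\OO(M_q(n))$ and is homogeneous of degree $\sum_i i\,\eps_i(x)$. Multiplication is a graded equivariant isomorphism
\[
\HH\otimes\big(\I\cap\OO(M_q(n))\big)\cong\OO(M_q(n)).
\]
\end{enumerate}
Part (1) holds after any specialization. Parts (2) and (3) hold over $K$, and over $\mathbb C$ if $q=1$ or $q$ is not a root of unity.
\end{corollary}

\begin{proof}
Part (1) is Theorem \ref{main}(3) for $\xi=0$. For the stated values of $q$ modules are semisimple, so $\OO=\bigoplus_\kappa V(\kappa)\otimes\T(V(\kappa),\one)$. This gives (2). By Remark \ref{leading} and Proposition \ref{basis} below, the basis is triangular with respect to \eqref{trace}, and $C_{x,\nu}$ has leading component $\lambda=\nu+d(x)$. The algebra $\OO(M_q(n))$ is the sum of the Peter--Weyl components indexed by partitions. Partitions are downward closed in $P^+$, and $\nu+d(x)$ is a partition exactly when $\nu$ is. This gives (3).
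\end{proof}

\begin{remark}
Part (3) makes the decomposition of \cite{AY} canonical. The degrees agree with the formula for generalized exponents in \cite{LLT} (compare \cite{C}). At $q=1$ the space $\HH$ differs in general from Kostant's. For $n=3$ it contains the traceless part of the adjugate matrix, which is not killed by differentiation along the identity matrix.
\end{remark}

\subsection{The tube algebra}
The \textbf{tube algebra} is $\bigoplus_{\kappa,\kappa'}\T(V^-(\kappa),V(\kappa'))$ with the product $*$, where undefined products are zero. Let $\mathcal Y_\xi$ be the set of elements of weight $\xi$ in $\bigsqcup_\kappa B(\kappa)$. The basis elements of type $\xi$ are the $C_{z^-,\nu,y}$ with $z,y\in\mathcal Y_\xi$ and $\nu\in P_\xi^+$. We rescale them by putting
\[
\widehat C_{z,\nu,y}=\sigma(y)^{-1}C_{z^-,\nu,y}.
\]
The \textbf{two-sided cells} are the classes of the preorder generated by the relation ``$C$ occurs in a left or right multiple of $C'$''.

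\begin{theorem}\label{cells}
Two basis elements lie in the same two-sided cell if and only if they have the same type. For elements of type $\xi$ we have
\[
\widehat C_{z,\nu,y}*\widehat C_{z',\nu',y'}\equiv\delta_{yz'}\sum_{\nu''}c_{\nu\nu'}^{\nu''}\,\widehat C_{z,\nu'',y'}
\]
modulo $\T^{<\xi}$ and the $q^{-1}\A_\infty$-span of the $\widehat C$ of type $\xi$. Thus the asymptotic ring of the cell is the based ring of finitely supported $\mathcal Y_\xi\times\mathcal Y_\xi$ matrices over the representation ring of $L_\xi$.
\end{theorem}

Now let $k$ be an algebraically closed field and let $q\in k^\times$ be arbitrary. A $\dot U_k$-module is \textbf{tilting} if it and its dual are filtered by Weyl modules $V(\lambda)_k$. Let $Z(\xi)$ be the indecomposable one of highest weight $\xi$. The \textbf{tube category} has the tilting modules as objects, the spaces $\T_k(Z^*,Z')$ as morphisms, and $*$ as composition. A module over it is a $k$-linear functor to vector spaces.

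\begin{theorem}\label{simples}
The simple modules of the tube category are in bijection with $(P\times T(k))/W$. More precisely, for a simple module $M$ there is a least $\xi\in P^+$ with $M(Z(\xi))\neq0$. This space is a line, on which an endomorphism $f$ acts by the value of $\pi f(v_\xi^-,v_\xi)$ at a point $t\in T(k)/W_\xi$. The pair $(\xi,t)$ determines $M$, and every pair occurs.
\end{theorem}

\section{The proof}

\subsection{Sketch of proof}
Take $G=SL_2$, $X=V(2m)$ and $Y=\one$, and let $x\in B(2m)$ have weight zero. For $\lambda\ge m$ there is one embedding $B(\lambda)\to B(2m)\otimes B(\lambda)$. It sends $c$ to $x\otimes c$ for the top $\lambda-m+1$ elements $c$, and it moves the remaining elements. At $q=\infty$ the trace of the corresponding intertwiner is therefore
\[
e^\lambda+e^{\lambda-2}+\dots+e^{2m-\lambda}=e^m\chi_{\lambda-m}.
\]
So separation of variables is already visible in the crystal.

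In Section \ref{fixed} we prove the general form of this identity. In Section \ref{lift} we correct the traces by lower terms, making them integral without changing their limits. In Section \ref{pf} we show that products through $V(\xi)$ are integral modulo lower types. The difference of the two sides of Theorem \ref{main}(3) is then integral, bar invariant and zero at $q=\infty$, so it vanishes.

\subsection{Fixed points in crystals}\label{fixed}
All crystals are crystals of based modules, with operators $e_i,f_i$ and with $\varphi_i=\eps_i+(\wt)_i$. The \textbf{$i$-value} of the $r$th factor of $b=b_1\otimes\dots\otimes b_n$ is
\[
\eps_i(b_r)-\sum_{j>r}(\wt b_j)_i .
\]
In the conventions of \cite{L}, the largest $i$-value is $\eps_i(b)$. The operator $e_i$ acts on the rightmost factor attaining it, and $f_i$ on the leftmost.

Write $b\sim b'$ if an isomorphism of connected components takes $b$ to $b'$. This relation is compatible with tensor products, and each class has exactly one element in $\bigsqcup_\lambda B(\lambda)$. We also use the following standard fact \cite[\S1]{Li}. If we apply the largest possible powers of the $e_i$ successively, along a reduced word for the longest element of $W$, then we reach a highest weight element.

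Fix a label $(x,\nu,y)$ of type $\xi$, and put $\eta=\nu+d(x)-d(y)$. Call a crystal element $c$ \textbf{admissible} if $\wt c=\eta$ and $\eps_i(c)\le\eps_i(y)$ for all $i\in I_\xi$. Note that
\begin{equation}\label{adm}
\eps_i(x)-\eta_i=\eps_i(y)-\nu_i\le\eps_i(y)\qquad(i\in I_\xi).
\end{equation}
An extremal element of weight $\eta$ has $\eps_i=\max(0,-\eta_i)$, so it is admissible. By \eqref{adm}, if $c$ is admissible then so is
\[
c[n]=x^{\otimes n}\otimes c\otimes y^{\otimes n}.
\]

\begin{lemma}\label{stab}
There is an element $s=s(x,\nu,y)\in\bigsqcup_\lambda B(\lambda)$ such that every admissible $c$ satisfies $c[n]\sim s$ for all large $n$. It is admissible, and $x\otimes s\otimes y\sim s$.
\end{lemma}

\begin{proof}
It suffices to show that $c[n]\sim c'[n]$ for large $n$ whenever $c,c'$ are admissible, since we may then take $c'=c[1]$.

Fix possibly empty tensors $a,b$ and consider $a\otimes c[m]\otimes b$ for large $m$. The $i$-values of the factors of $a$ and $b$, and of the outermost $x$ and $y$ in $c[m]$, do not depend on $m$. They are also unchanged when $c$ is replaced by $c'$. We claim that the rightmost maximum occurs at one of these factors.

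If $\xi_i>0$, the values strictly decrease as we move inward in each of the blocks $x^{\otimes m}$ and $y^{\otimes m}$, and the value of $c$ tends to $-\infty$ with $m$. If $\xi_i=0$, admissibility and \eqref{adm} show that no factor of $c[m]$ has a larger value than its rightmost factor. This proves the claim.

So $\eps_i(a\otimes c[m]\otimes b)$ is the same for all large $m$, and for $c$ and $c'$. If it is positive, then
\[
e_i(a\otimes c[m]\otimes b)=a'\otimes c[m-1]\otimes b',
\]
where $a',b'$ are again the same for all large $m$, and for $c$ and $c'$. Now start with $a,b$ empty, and apply maximal powers of the $e_i$ along a reduced word for the longest element. For large $n$, one fixed sequence of operators takes both $c[n]$ and $c'[n]$ to highest weight elements. These have the same weight, so $c[n]\sim c'[n]$.
\end{proof}

If $s(x,\nu,y)\in B(\lambda)$, there is a unique crystal embedding
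\[
\beta_{x,\nu,y}:B(\lambda)\to B_X\otimes B(\lambda)\otimes B_Y,\qquad s\mapsto x\otimes s\otimes y.
\]
Here an embedding means an isomorphism onto a connected component. For any embedding $\beta$ of this form let $\tau(c)$ be the middle factor of $\beta(c)$, and put $\Fix\beta=\{c:\tau(c)=c\}$.

\begin{theorem}\label{crystal}
The map $(x,\nu,y)\mapsto\beta_{x,\nu,y}$ is a bijection from the labels to the embeddings $B(\lambda)\to B_X\otimes B(\lambda)\otimes B_Y$, with $\lambda$ ranging over $P^+$. If $\beta=\beta_{x,\nu,y}$ has type $\xi$, then $\beta(c)=x\otimes c\otimes y$ for every $c\in\Fix\beta$, and
\[
\sum_{c\in\Fix\beta}e^{\wt c}=e^{d(x)-d(y)}\chi^\xi_\nu .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: the outer factors.} Iterating an embedding $\beta$ in the middle factor gives embeddings
\begin{equation}\label{iterate}
c\mapsto x_1\otimes\dots\otimes x_n\otimes\tau^n(c)\otimes y_n\otimes\dots\otimes y_1 .
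\end{equation}
So each $c$ determines an infinite sequence of pairs $(x_j,y_j)$. Since $f_i$ changes one factor, the sequences of $c$ and $f_ic$ differ in at most one term. As $B(\lambda)$ is connected, any two of the sequences eventually agree. The sequence of $\tau(c)$ is the shift of that of $c$. Hence all the sequences are eventually equal to one constant pair $(x,y)$.

In particular $\beta(c)=x\otimes\tau(c)\otimes y$ for every periodic point $c$ of $\tau$. Such points exist because $B(\lambda)$ is finite. Put $\xi=\wt y$. Summing weights over a periodic orbit gives $\wt x=-\xi$, so the weight is constant on the orbit. Next sum the inequalities
\[
\eps_i(c)\ge\eps_i(\tau c)-\xi_i
\]
over the orbit. This shows that $\xi$ is dominant, and that $\eps_i$ is constant on the orbit for $i\in I_\xi$. For such $i$ the middle factor of $\beta(c)$ thus has the largest $i$-value. The tensor product rule now gives, for periodic $c$ and $i\in I_\xi$:
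\begin{itemize}
\item[(a)] $\eps_i(c)\ge\eps_i(y)$, and $e_i$ acts on the middle factor of $\beta(c)$ exactly when this inequality is strict;
\item[(b)] $\varphi_i(c)\ge\eps_i(x)$, and $f_i$ acts on the middle factor of $\beta(c)$ exactly when this inequality is strict.
\end{itemize}

\emph{Step 2: periodic points are fixed.} If (a) is strict, then $e_i$ commutes with $\tau$ on the orbit of $c$, so $e_ic$ is periodic with the same period $p$. Repeating this, we reach a point $c_0$ of period $p$ with $\eps_i(c_0)=\eps_i(y)$ for all $i\in I_\xi$. By (b), the weight $\nu=\wt c_0-d(x)+d(y)$ lies in $P^+_\xi$. So $(x,\nu,y)$ is a label and $c_0$ is admissible for it. Since $c_0\sim c_0[pn]$ for all $n$, Lemma \ref{stab} gives $c_0=s(x,\nu,y)$. The same applies to $\tau(c_0)$. Hence $p=1$ and $\beta=\beta_{x,\nu,y}$. This proves surjectivity.

\emph{Step 3: $\Fix\beta$ is connected.} For large $n$ the map $\tau^n$ sends $B(\lambda)$ onto $\Fix\beta$. By \eqref{iterate}, the element $\tau^n(f_ic)$ is either $\tau^n(c)$ or $f_i\tau^n(c)$. So $\Fix\beta$ is connected as a full subgraph of $B(\lambda)$. If $c$ and $f_ic$ are both fixed, then $f_i$ acts on the middle factor of $\beta(c)$. Its value $\eps_i(c)-\xi_i$ then equals $\eps_i(c)$, so $i\in I_\xi$. Thus (a) and (b) describe all the edges of $\Fix\beta$.

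\emph{Step 4: the character.} Let $\beta=\beta_{x,\nu,y}$ for an arbitrary label. Then $s\in\Fix\beta$, so $(x,y)$ is the pair of Step 1. Let $u$ be an extremal element of weight $\nu$, and let $B^\xi(\nu)$ be its component for the operators with $i\in I_\xi$. This is the irreducible $L_\xi$-crystal of highest weight $\nu$. Let $h$ be a highest weight element of weight $d(x)$, and $l$ a lowest weight element of weight $-d(y)$. Put
\[
c_b=h\otimes b\otimes l\qquad(b\in B^\xi(\nu)).
\]
Fix $i\in I_\xi$ and subtract $\eps_i(y)$ from all the $i$-values in $c_b[n]$. The result is $\eps_i(b)$ at the factor $b$, it is $0$ at every factor to the right, and it is $\eps_i(b)-\varphi_i(b)$ at every factor to the left. Therefore
\begin{equation}\label{shift}
\eps_i(c_b[n])=\eps_i(b)+\eps_i(y),\qquad\varphi_i(c_b[n])=\varphi_i(b)+\eps_i(x).
\end{equation}
Moreover $e_i$ and $f_i$ act on the factor $b$ whenever they do not kill $b$.

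In particular $c_u$ is admissible. Choose $n$ with $c_u[n]\sim s$, and define $\theta(b)\in B(\lambda)$ by $\theta(b)\sim c_b[n]$. We have $\theta(u)=s$. By \eqref{shift}, (a) and (b), the map $\theta$ sends $B^\xi(\nu)$ into $\Fix\beta$, and it is bijective on the edges at each vertex. By Step 3 it is onto. Suppose $\theta(b)=\theta(b')$. A sequence of operators $e_i$ taking $b$ to $u$ is then defined on $b'$, and takes $b'$ to an element of weight $\nu$. That element is $u$, so $b=b'$.

Thus $\theta$ is a bijection which shifts weights by $d(x)-d(y)$. This proves the character formula. The formula shows that $\beta$ determines $\nu$, which proves injectivity.
\end{proof}

\begin{remark}\label{leading}
If $Y=\one$, then $\beta_{x,\nu,v_0}$ is defined on $B(\lambda)$ with $\lambda=\nu+d(x)$. Indeed, $v_\lambda$ is admissible and $x\otimes v_\lambda\sim v_\lambda$.
\end{remark}

\subsection{The canonical basis}\label{lift}
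Let $\beta$ be an embedding of $B(\lambda)$ as above, and write $\lambda=\lambda(\beta)$. Apply Lemma \ref{proj} to $M=X\otimes V(\lambda)\otimes Y$ and the element $\beta(v_\lambda)$. This gives an intertwiner $\Phi_\beta$, and we put $t_\beta=\tr\Phi_\beta$. By \eqref{trace}, the $t_\beta$ form a bar invariant $K$-basis of $\T(X,Y)$.

The coefficient of $c\in B(\lambda)$ in $\Phi_\beta(x'\otimes c\otimes y')$ lies in $\A_\infty$. Its value at $\infty$ is $1$ if $\beta(c)=x'\otimes c\otimes y'$, and $0$ otherwise. So for $\beta=\beta_{x,\nu,y}$, Theorem \ref{crystal} gives
\begin{equation}\label{limit}
\pi t_\beta(x',y')\equiv\delta_{xx'}\delta_{yy'}\,e^{d(x)-d(y)}\chi^\xi_\nu\pmod{q^{-1}\A_\infty[P]}.
\end{equation}

The next argument is a variant of the usual construction of canonical bases.

\begin{proposition}\label{basis}
There are bar invariant elements $C_\beta\in\T_\A(X,Y)$ with
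\[
C_\beta\in t_\beta+\sum_{\lambda(\gamma)<\lambda(\beta)}q^{-1}\A_\infty\,t_\gamma .
\]
For saturated $\Lambda$, those with $\lambda(\beta)\in\Lambda$ form a basis of the $\A$-module $\T_\A[\Lambda]$ of integral covariants with values in $\Sc_\Lambda^*$.
\end{proposition}

\begin{proof}
Let $\lambda$ be maximal in $\Lambda$. The module $V^-(\lambda)_\A\otimes M_\A$ is generated by $v_\lambda^-\otimes M_\A$. So the invariant form attached to $\Phi:M\to V(\lambda)$ is integral on it exactly when $v_\lambda^-\circ\Phi$ is integral on $M_\A$. By Lemma \ref{proj} this means that $\Phi\in\bigoplus\A\Phi_\beta$. Theorem \ref{PW} and Lemma \ref{exact} now give an exact sequence
\begin{equation}\label{seq}
0\to\T_\A[\Lambda\setminus\lambda]\to\T_\A[\Lambda]\to\bigoplus_{\lambda(\beta)=\lambda}\A\Phi_\beta\to0 ,
\end{equation}
whose last map takes the $\lambda$-component in \eqref{trace}. Hence the assertion about bases follows once the relevant $C_\beta$ exist.

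We construct $C_\beta$ by induction on $\lambda=\lambda(\beta)$. Put $\Lambda=\{\mu\in P^+:\mu\le\lambda\}$. Let $D\subset K$ be the ring of functions whose Laurent expansion at $\infty$ has integer coefficients. The vectors of $\Phi_\beta(M_\A)$ pair integrally with $V^-(\lambda)_\A$, and the Gram matrix of $B(\lambda)$ is invertible over $D$. So these vectors lie in the $D$-span of $B(\lambda)$, and $t_\beta$ takes values in $D$ on $X_\A\otimes\Sc_{\Lambda,\A}\otimes Y_\A$.

Lift $\Phi_\beta$ to $f\in\T_\A[\Lambda]$ by \eqref{seq}. Then $f-t_\beta$ is a $D$-valued invariant form on $X_\A\otimes\Sc_{\Lambda\setminus\lambda,\A}\otimes Y_\A$. By induction and Lemma \ref{exact},
\[
f=t_\beta+\sum_{\lambda(\gamma)<\lambda}a_\gamma C_\gamma,\qquad a_\gamma\in D .
\]
By Lemma \ref{bar}(1), $\bar a_\gamma-a_\gamma\in\A$. This Laurent polynomial is anti-invariant, so it equals $\bar p_\gamma-p_\gamma$ for some $p_\gamma\in\A$. Then $a_\gamma-p_\gamma$ is bar invariant. Since it lies in $D$, there is a bar invariant $p'_\gamma\in\A$ with $a_\gamma-p_\gamma-p'_\gamma\in q^{-1}\A_\infty$. We take
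\[
C_\beta=f-\sum_\gamma(p_\gamma+p'_\gamma)C_\gamma .\qedhere
\]
\end{proof}

\subsection{Proof of main theorem}\label{pf}
Put $C_{x,\nu,y}=C_{\beta_{x,\nu,y}}$. By Proposition \ref{basis} and \eqref{limit}, these elements form a basis satisfying the congruence in part (1). The characters of a Levi subgroup are linearly independent, so this congruence has the following consequence.

\begin{lemma}\label{detect}
Let $f=\sum a_{x,\nu,y}C_{x,\nu,y}\ne0$, and suppose that $a_{x,\nu,y}$ has the largest degree $r$ among the coefficients. Then $\pi f(x,y)$ has a coefficient of degree $r$.
\end{lemma}

A nonzero bar invariant Laurent polynomial has degree $\ge0$. Applying the lemma to the difference of two candidates proves the uniqueness in part (1).

For part (4), the difference $\pi C_{v_\xi^-,\nu,v_\xi}(v_\xi^-,v_\xi)-\chi^\xi_\nu$ has coefficients in $q^{-1}\mathbb Z[q^{-1}]$. It is bar invariant by Lemma \ref{bar}(2), so it is zero.

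For parts (2) and (3) we must control denominators, because the identity of $V(\xi)$ need not lie in $V(\xi)_\A\otimes V^-(\xi)_\A$. We use the unit of $\Sc_{\Xi,\A}$ in its place.

Let $N$ be a $U\otimes U$-module. Two commuting copies of $U$ act on
\[
X\otimes\Sc_\Lambda\otimes N\otimes\Sc_\Lambda\otimes Y
\]
by \eqref{action}. The first acts on the first three factors, using the first action on $N$. The second acts on the last three, using the second action. Let $\T(X,N,Y)$ be the union over $\Lambda$ of the spaces of invariant forms. We define it in the same way over $\A$ and over $k$. If $X,N,Y$ are Weyl filtered, the displayed module is Weyl filtered for $G\times G$, and Lemma \ref{exact} applies to it.

For $F\in\T(X,N,Y)$, and $n\in N$ invariant under $\Delta(U)$, we obtain a covariant
\[
F[n](x,y)(w)=F(x\otimes w_{(1)}\otimes n\otimes w_{(2)}\otimes y).
\]
It is integral when $F$ and $n$ are, since $\OO_\A$ is a ring. Over a field we have $\T(X,Z\otimes Z^*,Y)=\T(X,Z)\otimes\T(Z^*,Y)$, and $(f\otimes g)[\mathrm{id}_Z]=f*g$.

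\begin{lemma}\label{integral}
Let $f\in\T_\A(X,V(\xi))$, $g\in\T_\A(V^-(\xi),Y)$ and $\Xi=\{\eta\in P^+:\eta\le\xi\}$. There is an $F\in\T_\A(X,\Sc_{\Xi},Y)$ such that $F[1]-f*g$ is a sum of products through the $V(\eta)$ with $\eta<\xi$.
\end{lemma}

\begin{proof}
By Theorem \ref{PW} and Lemma \ref{exact}, the form $f\otimes g$ extends from $N=V(\xi)_\A\otimes V^-(\xi)_\A$ to $N=\Sc_{\Xi,\A}$. Let $F$ be an extension. Over $K$ we have $1=\sum_{\eta\le\xi}\mathrm{id}_{V(\eta)}$, and the term $\eta=\xi$ contributes $f*g$.
\end{proof}

Denote the three spaces in part (2) by $\T_a^\Xi$, $\T_b^\Xi$ and $\T_c^\Xi$. By \eqref{piprod} we have $\T_b^\Xi\subset\T_c^\Xi$. By Lemma \ref{detect}, the space $\T_c^\Xi$ contains no nonzero combination of basis elements with types outside $\Xi$. So the three spaces coincide as soon as $\T_a^\Xi\subset\T_b^\Xi$.

We show by induction on $\xi$ that every basis element of type $\xi$ lies in $\T_b^{\le\xi}$, and we prove part (3) at the same time. By induction, part (2) holds for $\{\eta<\xi\}$. Put
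\[
h=C_{x,\nu,v_\xi}*C_{v_\xi^-,\nu',y}-\sum_{\nu''}c_{\nu\nu'}^{\nu''}C_{x,\nu'',y}.
\]
Expand $h$ in the basis, and let $h'$ be the result of deleting the terms of type $<\xi$. The coefficients of $h'$ are bar invariant by Lemma \ref{bar}(3). They lie in $\A$ by Lemma \ref{integral} and the equality $\T_a^{<\xi}=\T_b^{<\xi}$.

Let $x'\in B_X$ and $y'\in B_Y$, where $\eta=\wt y'$ is dominant and not $<\xi$. Then $\pi h'(x',y')=\pi h(x',y')$, because $\T_a^{<\xi}=\T_c^{<\xi}$. We claim that this lies in $q^{-1}\A_\infty[P]$.

If $\eta\neq\xi$, the product contributes zero by \eqref{piprod}, and the claim follows from part (1). If $\eta=\xi$, the product contributes
\[
\pi C_{x,\nu,v_\xi}(x',v_\xi)\;\pi C_{v_\xi^-,\nu',y}(v_\xi^-,y')
\equiv\delta_{xx'}\delta_{yy'}\,e^{d(x)-d(y)}\chi^\xi_\nu\chi^\xi_{\nu'}.
\]
This cancels the contribution of the sum modulo $q^{-1}$, and the claim follows again.

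If $h'\ne0$, the largest degree of its coefficients is $\ge0$, and Lemma \ref{detect} contradicts the claim. So $h'=0$, which is part (3). Taking $\nu'=0$ shows that $C_{x,\nu,y}\in\T_b^{\le\xi}$. This finishes the induction and proves Theorem \ref{main}. \qed

\subsection{Proof of Theorem \ref{cells}}
Let $y\in B(\kappa)$. By \eqref{dual} and almost orthonormality, the vector dual to $y$ in $V(\kappa)^*$ is $\sigma(y)(y^-+r)$. Here $r$ is a $q^{-1}\A_\infty$-combination of basis vectors of $V^-(\kappa)$. Also $d(y^-)=d(y)$, since $\eps_i(y^-)=\varphi_i(y)$, and this equals $\eps_i(y)$ when $(\wt y)_i=0$.

Suppose that $y,z'\in B(\kappa)$ have weight $\xi$, and consider
\[
f=\sigma(y)^{-1}C_{z^-,\nu,y}*C_{z'^-,\nu',y'}-\delta_{yz'}\sum_{\nu''}c_{\nu\nu'}^{\nu''}C_{z^-,\nu'',y'}.
\]
By Theorem \ref{main}(2)(c) and \eqref{piprod}, each $\T^\Xi$ is an ideal. So $f$ involves only types $\le\xi$. By \eqref{piprod}, Theorem \ref{main}(1) and the preceding paragraph, the values of $\pi f$ on basis vectors of weights $(-\xi,\xi)$ lie in $q^{-1}\A_\infty[P]$. Deleting the terms of type $<\xi$ does not change these values. By Lemma \ref{detect}, the remaining coefficients have negative degree. Dividing by $\sigma(y')$ gives the product formula.

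Since the $\T^\Xi$ are ideals, elements of one cell have the same type. Conversely, let $\nu^*$ be the highest weight of the $L_\xi$-module dual to that of highest weight $\nu$. The product formula shows that $\widehat C_{z_1,0,y}$ occurs in $\widehat C_{z_1,\nu^*,z}*\widehat C_{z,\nu,y}$, and that $\widehat C_{z_1,\nu_1,y_1}$ occurs in $\widehat C_{z_1,0,y}*\widehat C_{y,\nu_1,y_1}$. So all elements of type $\xi$ lie in one cell. \qed

\subsection{Proof of Theorem \ref{simples}}
We use the following standard facts, for $G$ and for $G\times G$ (see \cite{Do,Ri}). The $\dot U_k$-modules whose dominant weights lie in a saturated set $\Xi$ are the modules over $\Sc_{\Xi,k}$. This algebra is quasi-hereditary. Its standard modules are the Weyl modules, and its costandard modules are duals of Weyl modules. In particular, taking invariant forms is exact on Weyl filtered modules over $k$. Every Weyl filtered $\Sc_{\Xi,k}$-module embeds in a tilting $\Sc_{\Xi,k}$-module with Weyl filtered quotient.

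For Weyl filtered $\dot U_k$-modules $X,Y$ put
\[
J^\Xi(X,Y)=\{F[1]:F\in\T_k(X,\Sc_{\Xi,k},Y)\}.
\]

\begin{lemma}\label{J}
$ $
\begin{enumerate}
\item $J^\Xi(X,Y)$ contains all products through $\Sc_{\Xi,k}$-modules, and it is spanned by the products through the $Z(\eta)$ with $\eta\in\Xi$.
\item If $X,Y$ are specializations of based modules, then $J^\Xi(X,Y)$ is spanned by the basis elements with type in $\Xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an $\Sc_{\Xi,k}$-module $Z$, the action map $\Sc_{\Xi,k}\to Z\otimes Z^*$ is equivariant and sends $1$ to $\mathrm{id}_Z$. Pulling back $f\otimes g$ shows that $f*g\in J^\Xi$.

Conversely, embed $\Sc_{\Xi,k}$ in a tilting module for $G\times G$, with Weyl filtered quotient. This module can be taken to be a sum of modules $Z(\eta)\otimes Z(\eta')^*$ with $\eta,\eta'\in\Xi$. Any $F$ extends to it. Each component of $1$ is an invariant vector, that is, a homomorphism $t:Z(\eta')\to Z(\eta)$. The covariant $(f\otimes g)[t]$ is the product through $Z(\eta')$ of $f(-,t(-))$ and $g$. This proves (1).

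For (2) we may work over $\A$, since all the spaces of forms commute with extension of scalars. Each $F[1]$ is integral and lies in $\T^\Xi$, so it is an $\A$-combination of the stated basis elements. Conversely, apply Lemma \ref{integral} to $C_{x,\nu,v_\xi}$ and $C_{v_\xi^-,0,y}$, where $\xi\in\Xi$, and pull $F$ back to $\Sc_{\Xi,\A}$. By Theorem \ref{main}(3), the covariant $F[1]$ equals $C_{x,\nu,y}$ plus an $\A$-combination of elements of lower type. Induction on $\xi$ finishes the proof.
\end{proof}

Put $Z=Z(\xi)$, $V=V(\xi)_k$ and $V^-=V^-(\xi)_k$. We have inclusions $V\subset Z$ and $V^-\subset Z^*$ with Weyl filtered quotients. We normalize them so that $v_\xi^-(v_\xi)=1$. The dominant weights of $Z/V$ and of $(Z^*/V^-)^*$ are all $<\xi$.

\begin{proposition}\label{HC}
The map $\gamma(f)=\pi f(v_\xi^-,v_\xi)$ is a surjective algebra homomorphism $\T_k(Z^*,Z)\to k[P]^{W_\xi}$, with kernel $J^{<\xi}(Z^*,Z)$.
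\end{proposition}

\begin{proof}
The weight space $Z_\xi$ is a line, so $\gamma$ is a homomorphism by \eqref{piprod}. The same formula and Lemma \ref{J}(1) show that it kills $J^{<\xi}$. By exactness, restriction maps $\T_k(Z^*,Z)$ onto $\T_k(V^-,V)$, and $J^{<\xi}(Z^*,Z)$ onto $J^{<\xi}(V^-,V)$. The $\chi_\nu^\xi$ form a basis of $k[P]^{W_\xi}$. So Theorem \ref{main}(4) and Lemma \ref{J}(2) show that on $\T_k(V^-,V)$ the map $\gamma$ has image $k[P]^{W_\xi}$ and kernel $J^{<\xi}(V^-,V)$.

It remains to show that a covariant vanishing on $V^-\times V$ lies in $J^{<\xi}$. By exactness, it is a sum of covariants pulled back from $\T_k(Z^*,Z/V)$ and $\T_k(Z^*/V^-,Z)$. These are products through $Z/V$ and $(Z^*/V^-)^*$ respectively, in which the other factor is the scalar valued evaluation pairing. Lemma \ref{J}(1) applies to both.
\end{proof}

Recall that evaluation at an object $Z$ of a linear category is a bijection from the simple modules not vanishing at $Z$ to the simple modules of the endomorphism algebra of $Z$.

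Let $M$ be simple, and choose $\xi$ minimal with $M(Z(\xi))\ne0$. By Lemma \ref{J}(1), the ideal $J^{<\xi}$ acts by zero. By Proposition \ref{HC}, the space $M(Z(\xi))$ is a simple $k[P]^{W_\xi}$-module. So it is a line, given by a point $t\in T(k)/W_\xi$, and $(\xi,t)$ determines $M$.

Suppose also that $M(Z(\eta))\neq0$. As $M$ is simple, some endomorphism of $Z(\xi)$ factoring through $Z(\eta)$ acts nontrivially. Its image under $\gamma$ is nonzero, so $\xi$ is a weight of $Z(\eta)$ by \eqref{piprod}. Hence $\xi\le\eta$, and $\xi$ is least.

Finally, let $(\xi,t)$ be any pair. Take the quotient of the tube category by the ideal generated by the objects $Z(\eta)$ with $\eta<\xi$. In this quotient $Z(\xi)$ has endomorphism algebra $k[P]^{W_\xi}$. The character $t$ therefore comes from a simple module of the quotient, and this module has the pair $(\xi,t)$. The pairs are in bijection with $(P\times T(k))/W$, because $W_\xi$ is the stabilizer of $\xi$. This proves Theorem \ref{simples}. \qed

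\end{document}
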